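\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\pt}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Minimal mass blowup and exponential growup]{Minimal mass blowup and exponential growup for a quadratic Schr\"odinger system without mass resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
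We consider the $L^2$-critical quadratic Schr\"odinger system on $\R^4$ for every mass ratio $\kappa\ne1/2$, where both the Galilean and the pseudo-conformal symmetry fail. Without symmetry or decay assumptions, we classify the $H^1$-solutions with the ground state charge whose gradient norm tends to infinity. The answer depends on the sign of $E-|P|^2/(2m)$, where $E$ is the energy, $P$ is the momentum, and $m$ is an effective mass of the ground state. If it is negative, all solutions are bounded. If it is positive, there is exactly one such solution up to symmetries, and it blows up in finite time. If it vanishes and $P\neq0$, there is again exactly one. That solution exists for all positive times, and its $H^1$-norm grows exponentially, which cannot happen at this charge under mass resonance.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper concerns the system
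\begin{equation}\label{NLS}
\left\{\begin{aligned}
&i\pt_tu+\Delta u=-2v\bar u,\\
&i\pt_tv+\kappa\Delta v=-u^2,
\end{aligned}\right.
\qquad(t,x)\in\R\times\R^4,\quad\kappa>0 .
\end{equation}
Write $U=(u,v)$, $D=\operatorname{diag}(1,\kappa)$, $G=\operatorname{diag}(1,2)$, and $N(U)=\Re\int u^2\bar v$. Let $(\cdot,\cdot)$ be the real inner product of $L^2(\R^4;\mathbb C^2)$. The flow conserves
\begin{align*}
\tag{Energy}E(U)&=\tfrac12(D\nabla U,\nabla U)-N(U),\\
\tag{Charge}Q(U)&=\tfrac12(GU,U),\\
\tag{Momentum}P(U)&=\tfrac12(-i\nabla U,U).
\end{align*}
The system reads $\pt_tU=-iE'(U)$, where $E'(U)=-D\Delta U-N'(U)$ and $N'(U)=(2v\bar u,u^2)$. It is locally well-posed in $H^1$ \cite{HOT}. If the forward maximal time $T_+$ is finite, then $\|\nabla U(t)\|_{L^2}\to\infty$ as $t\uparrow T_+$. Scaling, gauge transformations and translations act by
\[
\cT_{\lam,\gamma,z}U=\lam^{-2}e^{i\gamma G}U\Bigl(\frac{\cdot-z}{\lam}\Bigr).
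\]
They preserve $Q$, and the generator of scaling is $\Lambda=2+x\cdot\nabla$.

A ground state is a nonzero solution of $E'(\Phi)+G\Phi=0$ with least action $E+Q$. We denote the positive radial one by $\Phi=(\phi,\psi)$; see Proposition~\ref{prop:gs}. Put $Q_0=Q(\Phi)$. By \cite{HOT}, $E(\Phi)=0$ and
\begin{equation}\label{GN}
E(U)\ge\tfrac12\bigl(1-(Q(U)/Q_0)^{1/2}\bigr)(D\nabla U,\nabla U).
\end{equation}
In particular, solutions with $Q<Q_0$ are global and bounded in $H^1$.

\subsection{Blowup at the threshold charge}

Under the mass resonance condition $\kappa=1/2$, the system is Galilean and pseudo-conformally invariant. The pseudo-conformal image of the standing wave $e^{itG}\Phi$ then blows up with charge $Q_0$ \cite{HOT}. Dinh \cite{Dinh} showed that all finite time blowup at this charge comes from ground states in this way, in analogy with Merle's theorem \cite{M93}.

For $\kappa\ne1/2$ neither symmetry is available. Radial solutions below $Q_0$ scatter \cite{IKN19}. Radial solutions of negative energy blow up or grow up \cite{IKN20,DF}, and Nguyen and Dinh \cite{ND} recently excluded growup for them. In the nonradial setting, Fukaya, Hayashi and Inui \cite{FHI} constructed traveling waves and found that adding momentum to the data can turn an unbounded solution into a bounded one. They suggested that the nonradial dynamics differs essentially from the resonant case. In five dimensions, scattering below the ground state is now known to persist for all $\kappa$ \cite{IN}. In four dimensions, as far as we know, it has been open for $\kappa\neq1/2$ whether blowup occurs at the charge $Q_0$, and whether growup occurs at all.

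We call a solution \emph{concentrating} if $\|\nabla U(t)\|_{L^2}\to\infty$ as $t\uparrow T_+$, where $T_+$ may be finite or infinite. Our aim is to find all concentrating solutions with charge $Q_0$.

\subsection{Main results and comments}

The operator $L=E''(\Phi)+G$ acts on real and imaginary parts by
\[
L_\pm=\begin{bmatrix}-\Delta+1\mp2\psi&-2\phi\\-2\phi&-\kappa\Delta+2\end{bmatrix}.
\]
Here $L_-\ge0$ and $\ker L_-=\R G\Phi$. Let $Z_0$ and $Z=(Z_1,\dots,Z_4)$ be the solutions orthogonal to $G\Phi$ of
\[
L_-Z_0=\Lambda\Phi,\qquad L_-Z_l=-\pt_l\Phi .
\]
We define
\[
k=(L_-Z_0,Z_0)>0,\qquad m=(L_-Z_1,Z_1)>0,\qquad\cE=E-\frac{|P|^2}{2m}.
\]

\begin{theorem}\label{thm}
Let $\kappa\neq1/2$. There is a constant $\nu=\nu(\kappa)>0$ such that the following holds for $H^1$-solutions of \eqref{NLS} with charge $Q_0$ and prescribed values $(E,P)\in\R\times\R^4$ of the energy and momentum.
\begin{enumerate}[\rm(i)]
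\item If $\cE<0$, or if $\cE=0$ and $P=0$, every such solution is global and bounded in $H^1$.
\item If $\cE>0$, there is exactly one concentrating solution, up to gauge transformations and space-time translations. It has $T_+<\infty$, and
\[
\lim_{t\uparrow T_+}(T_+-t)\|\nabla U(t)\|_{L^2}=\frac{\|\nabla\Phi\|_{L^2}}{\sigma},\qquad\sigma=\Bigl(\frac{2\cE}k\Bigr)^{1/2}.
\]
\item If $\cE=0$ and $P\ne0$, there is exactly one concentrating solution, up to the same symmetries. It has $T_+=\infty$, and
\[
\lim_{t\to\infty}e^{-\sigma t}\|\nabla U(t)\|_{L^2}\in(0,\infty),\qquad\sigma=\Bigl(\frac{2\nu}k\Bigr)^{1/2}\frac{|P|^2}{m^2}.
\]
\end{enumerate}
In {\rm(ii)} and {\rm(iii)} there are $\lam(t)\to0$, $\gamma(t)$ and $z(t)$ such that $\|\cT_{\lam,\gamma,z}^{-1}U(t)-\Phi\|_{H^1}\lesssim\lam(t)$ and $z'(t)\to P/m$ as $t\uparrow T_+$.
\end{theorem}

\begin{remark}
For $\kappa=1/2$ one has $m=Q_0/2$ and $\cE\ge0$ at the charge $Q_0$, and $\cE=0$ only for Galilean boosts of standing waves. By (iii), as soon as $\kappa\neq1/2$ these traveling waves are replaced by solutions that shrink exponentially while they travel. Data with $\cE<0$ also appear (Lemma~\ref{lem:nu}). By scaling, solutions of type (iii) start arbitrarily close to $\Phi$ in $H^1$.
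\end{remark}

\begin{remark}
For the single $L^2$-critical equation on $\R^4$, growup at the minimal mass is impossible \cite{Dod}. Infinite time concentration for the cubic equation has been constructed with several bubbles in the plane \cite{MR}, and at the critical mass on the torus \cite{Chen}. The rates in those examples are logarithmic.
\end{remark}

\begin{remark}
The theorem does not describe these solutions backward in time. For $\cE\ge0$ it does not address solutions that are unbounded along one sequence of times and bounded along another. It also leaves open nonradial scattering below $Q_0$.
\end{remark}

The mechanism is the effective law
\[
\tfrac k2\lam_t^2=\cE+\nu|P/m|^4\lam^2
\]
for the scale of the bubble. The two components of a moving bubble prefer incompatible phases unless $\kappa=1/2$. The interaction energy depends on their mismatch through a cosine, and the sign of $\nu$ comes from $1-\cos\vartheta\le\vartheta^2/2$.

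We use modulation theory \cite{W85}, Merle's backward construction \cite{M90}, and the approach to minimal blowup of Rapha\"el and Szeftel \cite{RS}, which combines corrected profiles with an energy--virial functional. Krieger, Lenzmann and Rapha\"el \cite{KLR} used that approach to construct minimal blowup with prescribed momentum for the half-wave equation. The main obstacle to the classification here is that part of the energy might be carried by radiation of vanishing charge and ever higher frequency. In the absence of a pseudo-conformal law, we exclude this by the incoming/outgoing decomposition of Enss \cite{Enss}.

\subsection{Organization of the paper}

Section~\ref{sec:2} constructs the profiles, proves $\nu>0$, and gives part (i). Section~\ref{sec:3} derives the modulation equations and a virial identity. Existence and the asymptotics of all concentrating solutions are proved in Section~\ref{sec:4}, and uniqueness in Section~\ref{sec:5}. Appendix~\ref{sec:A} treats the ground state. From now on $\kappa\ne1/2$, and $\|\cdot\|$ is the $H^1$-norm.

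\section{Approximate profiles and the effective energy}\label{sec:2}

We rely on the following facts, proved in Appendix~\ref{sec:A}.

\begin{proposition}\label{prop:gs}
The ground states are the functions $\cT_{1,\gamma,z}\Phi$, where $\Phi$ is positive, radial and Schwartz. Moreover, $L\ge0$ on $\{G\Phi\}^\perp$, $\ker L_+=\operatorname{span}\{\pt_l\Phi\}$, and $\ker L_-=\R G\Phi$.
\end{proposition}

Scaling gives $L_+\Lambda\Phi=-2G\Phi$. By elliptic theory, $L_\pm^{-1}$ maps Schwartz functions orthogonal to the kernel to Schwartz functions. Also $(Z_l,\pt_{l'}\Phi)=-m\delta_{ll'}$, and $Z_0$ is radial.

Let $p=(b,\beta,\eta)\in\R\times\R^4\times\R$. Give $b,\beta$ weight one and $\eta$ weight two, and put $|p|=|b|+|\beta|+|\eta|^{1/2}$. The symbol $O_n$ denotes a polynomial in $p$, with constant or Schwartz coefficients, all of whose monomials have weight at least $n$. Fix an integer $K\ge15$. Implicit constants may depend on $K$.

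\begin{lemma}\label{lem:prof}
There are polynomials $W=\Phi+ibZ_0+i\beta\cdot Z+O_2$ and $B,\Gamma=O_2$ such that, with $\cX=-B\pt_b-\Gamma\cdot\pt_\beta$,
\begin{gather*}
\Psi:=E'(W)+GW-ib\Lambda W+i\beta\cdot\nabla W-i\cX W=O_{K+1},\\
Q(W)=Q_0+\eta+O_{K+1}.
\end{gather*}
They are equivariant under $O(4)$. Under $(b,\beta)\mapsto(-b,-\beta)$, $W$ changes to $\overline W$, while $B$ and $\Gamma$ are unchanged.
\end{lemma}

\begin{proof}
The choice $W=\Phi+ibZ_0+i\beta\cdot Z$, $B=0$, $\Gamma=0$ makes both errors $O_2$. Suppose they are $O_n$, with parts $\Psi_n$ and $q_n$ of weight $n$. Add terms $W_n,B_n,\Gamma_n$ of weight $n$. Since $\cX$ raises the weight, the errors become $O_{n+1}$ provided that
\begin{gather*}
L_+\Re W_n=B_nZ_0+\Gamma_n\cdot Z-\Re\Psi_n,\qquad(\Re W_n,G\Phi)=-q_n,\\
L_-\Im W_n=-\Im\Psi_n .
\end{gather*}
Orthogonality of the first right-hand side to $\nabla\Phi$ determines $\Gamma_n$. The second condition determines $B_n$, because
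\[
-2(\Re W_n,G\Phi)=(L_+\Re W_n,\Lambda\Phi)=kB_n-(\Re\Psi_n,\Lambda\Phi).
\]
The last equation is solvable, since $(\Psi,iGW)=-\cX Q(W)=O_{n+1}$ gives $(\Im\Psi_n,G\Phi)=0$. Taking $W_n\perp\ker L$ makes every step unique, and the symmetries follow.
\end{proof}

Put $h(p)=\cE(W(p))$ and $\pi(p)=P(W(p))$. By the symmetries, $h$, $B$ and $Q(W)$ are polynomials in $(b^2,|\beta|^2,\eta)$. The functions $\pi$ and $\Gamma$ are $\beta$ and $b\beta$ times such polynomials. Expanding $E+Q$ and $P$ at $\Phi$ gives
\begin{equation}\label{h}
\pi=\beta(m+O_2),\qquad h=\tfrac k2b^2-\eta-\nu|\beta|^4+\mathsf r .
\end{equation}
Here $\mathsf r$ stands for any sum of monomials in $(b^2,|\beta|^2,\eta)$ of weight at least four other than $|\beta|^4$. This formula defines $\nu$, which does not depend on $K$.

We have $\cX W=-iE'(W)-iGW-b\Lambda W+\beta\cdot\nabla W+i\Psi$. The invariances and the scaling of $E$ and $P$ therefore give
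\begin{equation}\label{Xh}
\cX h=-2bh+O_{K+1},\qquad\cX\pi=-b\pi+O_{K+1}.
\end{equation}
The second identity determines the leading term of $\Gamma$. After division by $b$, the first reads $B(k+O_2)-4\nu|\beta|^4=2h+\mathsf r$. Hence
\begin{equation}\label{B}
\Gamma=b\beta(1+O_2),\qquad kB=kb^2-2\eta+2\nu|\beta|^4+\mathsf r .
\end{equation}

Consider the twelve vectors
\[
\xi\in\{\Lambda W,\ iGW,\ \pt_lW,\ \pt_bW,\ \pt_{\beta_l}W,\ \pt_\eta W\}.
\]
At $p=0$ they are $\Lambda\Phi$, $iG\Phi$, $\pt_l\Phi$, $iZ_0$, $iZ_l$, and a real radial function $\rho$ with $(\rho,G\Phi)=1$. Since $k,m\neq0$ and $(\Lambda\Phi,G\Phi)=0$, the matrix $(\xi,i\xi')$ is invertible for small $p$. By the implicit function theorem, every $U$ near the orbit of $\Phi$ has a locally unique decomposition
\begin{equation}\label{dec}
U=\cT_{\lam,\gamma,z}(W(p)+\eps),\qquad(\eps,i\xi)=0\ \text{ for all }\xi,
\end{equation}
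with $|p|+\|\eps\|$ small. Put $H(\eps)=\frac12(L\eps,\eps)$. By Proposition~\ref{prop:gs}, the null directions of $H$ in $\{G\Phi\}^\perp$ are $\Lambda\Phi$, $\pt_l\Phi$ and $iG\Phi$. The conditions in \eqref{dec} exclude them. The usual compactness argument gives, for small $p$ and all $\eps\in H^1$,
\begin{equation}\label{coer}
c\|\eps\|^2\le H(\eps)+C\sum_\xi(\eps,i\xi)^2 .
\end{equation}

\begin{lemma}\label{lem:cons}
If $U$ has the form \eqref{dec} and $Q(U)=Q_0$, then
\begin{align}
\eta&=-Q(\eps)+O(|p|^{K+1}),\label{cQ}\\
\lam P&=\pi(b,\beta,0)+O(\|\eps\|^2+|p|^{K+1}),\label{cP}\\
\lam^2\cE&=h(b,\beta,0)+H(\eps)+O\bigl((|p|+\|\eps\|)\|\eps\|^2+|p|^{K+1}\bigr).\label{cE}
\end{align}
In particular,
\begin{equation}\label{apriori}
c(b^2+\|\eps\|^2)\le\lam^2\cE+C\lam^4|P|^4,\qquad|\beta|\lesssim\lam|P|+b^2+\|\eps\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Expand $Q$, $P$ and $E$ at $W$. By orthogonality, the linear terms of $Q$ and $P$ vanish, and $(E'(W),\eps)=(\Psi,\eps)$. This gives \eqref{cQ} and \eqref{cP}. In the energy, the term $-\eta$ of \eqref{h} combines with $\frac12(E''(\Phi)\eps,\eps)$ to give $H(\eps)$. Finally, \eqref{apriori} follows from \eqref{h} and \eqref{coer}.
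\end{proof}

\begin{lemma}\label{lem:nu}
We have $\nu>0$.
\end{lemma}

\begin{proof}
For real $f=(\phi\theta_1,\psi\theta_2)\in H^1$, integration by parts and density give
\begin{equation}\label{Lminus}
(L_-f,f)=\int\phi^2|\nabla\theta_1|^2+\kappa\psi^2|\nabla\theta_2|^2+\phi^2\psi\,\vartheta^2,\qquad\vartheta=2\theta_1-\theta_2 .
\end{equation}
Take $f=Z_1$. If $\vartheta\equiv0$, the equation for $Z_1$ decouples into
\[
(-\Delta+1-2\psi)(\phi\theta_1)=-\pt_1\phi,\qquad(-\kappa\Delta+2-\phi^2/\psi)(\psi\theta_2)=-\pt_1\psi .
\]
The only finite energy solutions odd in $x_1$ are $\theta_1=x_1/2$ and $\theta_2=x_1/(2\kappa)$. Then $\vartheta\equiv0$ forces $\kappa=1/2$. Hence $\vartheta\not\equiv0$.

Let $U_\tau=(\phi e^{i\tau\theta_1},\psi e^{i\tau\theta_2})$. Then $U_\tau\to\Phi$ in $H^1$ as $\tau\to0$, $Q(U_\tau)=Q_0$, and $P(U_\tau)=-\tau(Z_1,\nabla\Phi)=m\tau e_1$. By \eqref{Lminus} and Fatou's lemma, for small $\tau$,
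\[
\cE(U_\tau)=-\int\phi^2\psi\Bigl(\frac{\tau^2\vartheta^2}2-1+\cos\tau\vartheta\Bigr)\le-c\tau^4 .
\]
Decompose $U_\tau$ as in \eqref{dec}, so that $\lam\to1$. By \eqref{apriori} and \eqref{cP}, $b^2+\|\eps\|^2\lesssim\tau^4$ and $\beta/\tau\to e_1$. Then \eqref{cE} and \eqref{h} give $\cE(U_\tau)\ge-(\nu+o(1))\tau^4$. Thus $\nu\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}\,{\rm(i)}]
We use \cite[Proposition~2.1 and Lemma~2.11]{FHI}: if $E+Q$ tends to its least action value along a sequence, and the Nehari functional $(E'(U)+GU,U)$ tends to zero, then a subsequence converges in $H^1$ to a ground state, up to translations.

Suppose that $\|\nabla U(t_n)\|_{L^2}\to\infty$, and rescale $U(t_n)$ to have the kinetic energy of $\Phi$. The rescaled energies tend to zero, so this statement applies. Therefore $U(t_n)$ has the form \eqref{dec} with $\lam,p,\eps\to0$. If $\cE<0$, this contradicts \eqref{apriori}. If $E=0$ and $P=0$, the same statement applied to a constant sequence shows that $U$ is a rescaled standing wave.
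\end{proof}

The same argument shows that a concentrating solution with charge $Q_0$ has the form \eqref{dec} for all $t$ near $T_+$, with $\lam,p,\eps\to0$.

\section{Modulation equations and a virial identity}\label{sec:3}

Use the coordinates $\varpi=(\ell,\gamma,z,b,\beta,\eta)$, where $\ell=\log\lam$. Put $\cT=\cT_{\lam,\gamma,z}$ and $\cW(\varpi)=\cT W(p)$. Lemma~\ref{lem:prof} says that
\begin{equation}\label{inv}
X\cdot\pt\cW+iE'(\cW)=\cR:=i\lam^{-2}\cT\Psi,\qquad X=\lam^{-2}(-b,1,\lam\beta,-B,-\Gamma,0).
\end{equation}
Let $\varpi(t)$ be a $C^1$ curve, let $\pt_t\zeta=-iE''(\cW)\zeta+f$, and put $c_\alpha=(\zeta,i\pt_\alpha\cW)$. Differentiating \eqref{inv} with respect to $\varpi^\alpha$ shows that the terms containing $E''$ cancel in $\dot c_\alpha$. Thus
\begin{equation}\label{pair}
\dot c_\alpha=-(\pt_\alpha X)\cdot c+(f,i\pt_\alpha\cW)+\bigl(\zeta,i(\dot\varpi-X)\cdot\pt\pt_\alpha\cW\bigr)+(\zeta,i\pt_\alpha\cR).
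\end{equation}

Let $U$ be a solution with charge $Q_0$ of the form \eqref{dec}. Its parameters are $C^1$, since $U\in C^1H^{-1}$. The remainder $\zeta=U-\cW=\cT\eps$ solves
\begin{equation}\label{zeta}
\pt_t\zeta=-iE''(\cW)\zeta+iN'(\zeta)-\cR-(\dot\varpi-X)\cdot\pt\cW .
\end{equation}
Define the time $s$ by $ds=\lam^{-2}dt$.

\begin{lemma}\label{lem:mod}
We have
\[
\Bigl|\frac{\lam_s}\lam+b\Bigr|+|\gamma_s-1|+\Bigl|\frac{z_s}\lam-\beta\Bigr|+|b_s+B|+|\beta_s+\Gamma|+|\eta_s|\lesssim\|\eps\|_{L^2}^2+|p|^{K-1},
\]
and
\begin{equation}\label{bs}
k(b_s+B)=(N'(\eps),\Lambda\Phi)+O\bigl((|p|+\|\eps\|)\|\eps\|_{L^2}^2+|p|^{K-1}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, assume that $\lam=1$, $\gamma=0$ and $z=0$ at the time considered. All $c_\alpha$ vanish identically. So \eqref{pair} is a linear system for $\dot\varpi-X$, whose matrix is within $O(\|\eps\|)$ of the invertible matrix $(\pt_{\alpha'}\cW,i\pt_\alpha\cW)$. Its right-hand side is $(N'(\eps),\pt_\alpha\cW)+O(|p|^{K-1})$. This proves the first estimate. For \eqref{bs} take $\alpha=\ell$. At $p=0$, the product $(\pt_{\alpha'}\cW,i\Lambda\Phi)$ equals $k$ if $\alpha'=b$, and vanishes otherwise.
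\end{proof}

Fix a smooth radial function $a$ with $a'(0)=0$, whose second radial derivative is nonincreasing, equals $1$ for $|y|\le1$, and equals $|y|^{-2}$ for $|y|\ge2$. Then
\[
|\nabla a|\lesssim1,\qquad c\langle y\rangle^{-2}I\le\nabla^2a\le I,\qquad|\Delta a|\lesssim\langle y\rangle^{-1}.
\]
For $A\ge1$ put $a_A=A^2a(\cdot/A)$ and
\begin{gather*}
V_A=\tfrac12\Im\int\nabla a_A\cdot\bar\eps\,\nabla\eps,\qquad\|\eps\|_A^2=\|\eps\|_{L^2}^2+\int\nabla^2a_A(\nabla\eps,\nabla\eps),\\
H_A=H(\eps)-\tfrac12\int(I-\nabla^2a_A)(D\nabla\eps,\nabla\eps).
\end{gather*}
Clearly $|V_A|\lesssim A\|\eps\|^2$. For large $A$ we also have
\begin{equation}\label{loccoer}
H_A\ge c\|\eps\|_A^2 .
\end{equation}
To see this, take a partition $\chi_1^2+\chi_2^2=1$ at scale $A$, with $\chi_1=1$ on $|y|\le A/2$ and $\operatorname{supp}\chi_1\subset\{|y|\le A\}$. Apply \eqref{coer} to $\chi_1\eps$. The commutators, the orthogonality defects, and the potential term on $\operatorname{supp}\chi_2$ contribute $o(1)\|\eps\|_{L^2}^2$ as $A\to\infty$.

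\begin{lemma}\label{lem:vir}
Let $\cV=-kb+V_A$. If $A=\delta/\lam$ with $\delta>0$ fixed, then
\[
\cV_s=kB(b,\beta,0)+2H_A+O\bigl((|p|+\|\eps\|+A^{-1})\|\eps\|_A^2+|p|^{K-1}\bigr).
\]
If $A=\lam^{-1/2}$, the same holds with the additional error $O(|\lam_s/\lam|A\|\eps\|^2)$.
\end{lemma}

\begin{proof}
In the original variables, $V_A=\frac12\Im\int\nabla a_r(x-z)\cdot\bar\zeta\nabla\zeta$ with $r=\lam A$. Suppose first that $r$ is constant. We apply the localized virial computation to \eqref{zeta}; it is justified by regularization, since $\nabla a$ and its derivatives are bounded. With $\eps=(\eps_1,\eps_2)$, it gives
\begin{align*}
\pt_sV_A={}&\int\nabla^2a_A(D\nabla\eps,\nabla\eps)+(N'(\eps),\nabla a_A\cdot\nabla W)-\tfrac12\int\Delta a_A\Re(\eps_1^2\bar\eps_2)\\
&-\tfrac14\int\Delta^2a_A\,D\eps\cdot\bar\eps-\tfrac12\Im\int\nabla^2a_A\Bigl(\frac{z_s}\lam,\bar\eps\nabla\eps\Bigr)+O\bigl(\|\eps\|_{L^2}^3+|p|^{K-1}\bigr).
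\end{align*}
The last error comes from the last two terms of \eqref{zeta} and Lemma~\ref{lem:mod}. The cubic term is bounded by
\[
C\|\eps\|_{L^2}\|\eps\|_{L^4}\|\langle y/A\rangle^{-1}\eps\|_{L^4}\lesssim\|\eps\|\,\|\eps\|_A^2 .
\]
The two integrals on the second line are also within the stated error, and we may replace $\nabla a_A\cdot\nabla W$ by $y\cdot\nabla\Phi$.

Now add $-kb_s$, using \eqref{bs}. We have
\[
(N'(\eps),y\cdot\nabla\Phi-\Lambda\Phi)=-(N''(\Phi)\eps,\eps).
\]
By \eqref{B} and \eqref{cQ}, $kB(p)=kB(b,\beta,0)+2Q(\eps)$ up to the stated error. The quadratic terms sum to $2H_A$. If $r$ varies, the additional term is controlled by $|r\pt_r\nabla a_r|\lesssim r$.
\end{proof}

\section{Existence and asymptotics of concentrating solutions}\label{sec:4}

Fix $(E,P)$ as in Theorem~\ref{thm}\,(ii) or (iii), and put $j=1$ or $j=2$ respectively. Constants may now depend on $(E,P)$. By \eqref{apriori} and \eqref{cQ}, the decomposition of a solution with these conserved quantities satisfies
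\begin{equation}\label{size}
|b|+\|\eps\|\lesssim\lam^j,\qquad|p|\lesssim\lam,\qquad|\lam_t|+|z_t|\lesssim1
\end{equation}
when $\lam$ is small.

By \eqref{h}, the map $(b^2,\beta)\mapsto(h,\pi)|_{\eta=0}$ is a local analytic diffeomorphism. Define $p_*(\lam)=(b_*,\beta_*,0)$ by $h(p_*)=\lam^2\cE$, $\pi(p_*)=\lam P$ and $b_*>0$. For $j=2$ this is possible because $\nu>0$. With $\sigma$ as in the theorem,
\[
b_*=\sigma\lam^j(1+O(\lam^2)),\qquad\lam b_*'=jb_*(1+O(\lam^2)),\qquad\beta_*=\lam P/m+O(\lam^3).
\]
By \eqref{Xh}, the vectors $\lam b_*(b_*',\beta_*')$ and $(B,\Gamma)(p_*)$ have the same image under $d(h,\pi)$, up to $O(\lam^{K+1})$. The inverse of this differential is $O(1/b_*)$. Hence
\begin{equation}\label{pstar}
\lam b_*(b_*',\beta_*')=(B,\Gamma)(p_*)+O(\lam^{K-1}).
\end{equation}
Fix a curve $\varpi_*(t)$ solving
\[
\lam_t=-b_*(\lam)/\lam,\qquad\gamma_t=\lam^{-2},\qquad z_t=\beta_*(\lam)/\lam,\qquad p=p_*(\lam).
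\]
Its scale $\lam_*(t)$ tends to zero as $t\uparrow T_*$. For $j=1$, $T_*$ is finite and $\lam_*/(T_*-t)\to\sigma$. For $j=2$, $T_*=\infty$ and $e^{\sigma t}\lam_*$ has a positive limit. Put $\cW_*(t)=\cW(\varpi_*(t))$.

The following proposition gives everything in Theorem~\ref{thm}\,(ii) and (iii) except uniqueness.

\begin{proposition}\label{prop:main}
There is a solution with charge $Q_0$, energy $E$ and momentum $P$ such that
\begin{equation}\label{close}
\|U(t)-\cW_*(t)\|\lesssim\lam_*(t)^{K/3}\qquad\text{for $t$ near }T_* .
\end{equation}
Conversely, every concentrating solution with these conserved quantities satisfies \eqref{close} after a gauge transformation and a space-time translation.
\end{proposition}

We first show that, asymptotically, the radiation carries no energy.

\begin{lemma}\label{lem:enss}
If $\cE>0$, every concentrating solution has $T_+<\infty$ and $b/\lam\to\sigma$.
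\end{lemma}

\begin{proof}
Fix $\delta\in(0,1]$ and let $A=\delta/\lam$. By \eqref{size}, $\|\zeta\|_{L^2}\to0$, $\|\zeta\|\lesssim1$, and $\cV\to0$.

\emph{Step 1: space-time bounds.} Lemmas \ref{lem:vir} and \ref{lem:nu}, together with \eqref{B} and \eqref{loccoer}, give $\cV_s\ge c(b^2+|\beta|^4+\|\eps\|_A^2)$ near $T_+$. Thus, on some interval $J=[t_1,T_+)$,
\begin{equation}\label{mor}
\int_J\lam^{-2}(b^2+|\beta|^4+\|\eps\|_A^2)\,dt<\infty .
\end{equation}
In particular, $\|\zeta\|_{H^1(|x-z|\le\delta)}\in L^2(J)$.

Let $\chi$ be smooth, vanish for $|x|\le\delta/2$, and equal $1$ for $|x|\ge\delta$. Put $w=\chi(x-z)\zeta$. By \eqref{zeta},
\[
i\pt_tw+D\Delta w=f_1+f_2,\qquad f_1=[D\Delta,\chi]\zeta-i(z_t\cdot\nabla\chi)\zeta,\qquad f_2=-\chi N'(\zeta)+\chi F,
\]
where $F=-N''(\cW)\zeta-i\cR-i(\dot\varpi-X)\cdot\pt\cW$. The term $f_1$ is supported in $|x-z|\le\delta$ and belongs to $L^2(J;L^2)$. Since the profiles are Schwartz, their decay on $\operatorname{supp}\chi$ absorbs all negative powers of $\lam$. So
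\[
\|\chi F\|_{W^{1,4/3}}\lesssim\|\eps\|_A+|p|^{K-1}\in L^2(J).
\]
Also $\|\chi N'(\zeta)\|_{L^{4/3}}\lesssim\|\zeta\|_{L^2}\|w\|_{L^4}$. After increasing $t_1$, the endpoint Strichartz estimate \cite{KT} for the pair $(2,4)$ gives $w\in L^2(J;L^4)$. Hence $\zeta\in L^2(J;L^4)$. Since $\|\chi N'(\zeta)\|_{W^{1,4/3}}\lesssim\|\zeta\|\,\|\zeta\|_{L^4}$, we obtain $f_2\in L^2(J;W^{1,4/3})$.

\emph{Step 2: no energy remains away from the bubble.} By Step 1, the Duhamel integral of $f_2$ converges in $H^1$ at $T_+$. Moreover, $\|w(t)\|_{L^2}\to0$. Therefore, for some fixed $w_+\in H^1$,
\begin{align}
w(t)&=e^{itD\Delta}w_+-i\int_{t_1}^te^{i(t-\tau)D\Delta}f_1(\tau)\,d\tau+o_{H^1}(1),\label{past}\\
w(t)&=i\int_t^{T_+}e^{i(t-\tau)D\Delta}f_1(\tau)\,d\tau+o_{H^1}(1).\label{future}
\end{align}
For large $\mu$, take finitely many unit vectors $\omega_l$ and symbols $q_l(\xi/\mu)$ of order zero. Require that their sum equal $1$ for $|\xi|\ge2\mu$, and that the $l$-th be supported in $\{|\xi|\ge\mu,\ \xi\cdot\omega_l\ge|\xi|/\sqrt2\}$. Let $\Pi_l$ be the corresponding multipliers. With $M$ a large absolute constant, set
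\[
\Omega_l^\pm=\{x:|x-z(t)|\ge M\delta,\ \pm(x-z(t))\cdot\omega_l\ge0\}.
\]
We estimate $\nabla\Pi_lw(t)$ by \eqref{past} on $\Omega_l^-$ and by \eqref{future} on $\Omega_l^+$.

In both cases the angle between $x-z(t)$ and $(t-\tau)\xi$ is at least $\pi/4$. Points $x'\in\operatorname{supp}f_1(\tau)$ satisfy $|x'-z(t)|\le\delta+C|t-\tau|$. Hence, for $\kappa'\in\{1,\kappa\}$ and large $\mu$,
\[
|x-x'-2\kappa'(t-\tau)\xi|\gtrsim|x-z(t)|+|t-\tau||\xi| .
\]
Integrate by parts repeatedly on dyadic shells in $\xi$. This bounds the kernel of $\nabla\Pi_le^{i(t-\tau)D\Delta}$ at such $(x,x')$ by
\[
C_\delta\,\mu^{-1}\langle x-z(t)\rangle^{-3}\langle t-\tau\rangle^{-1}.
\]
So the integrals of $f_1$ contribute $O_\delta(\mu^{-1})$ in $L^2(\Omega_l^\pm)$. The frequencies below $2\mu$ contribute $O(\mu\|w\|_{L^2})=o(1)$. Consequently
\[
\limsup_{t\uparrow T_+}\|\nabla\zeta\|_{L^2(|x-z|\ge M\delta)}\lesssim\|\xi\widehat w_+\|_{L^2(|\xi|\ge\mu)}+C_\delta\mu^{-1}.
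\]
Let $\mu\to\infty$. Since $\delta$ was arbitrary, $\|\nabla\zeta\|_{L^2(|x-z|\ge\delta)}\to0$ for every $\delta>0$.

\emph{Step 3: the rate.} Step 2 gives $H-H_A=o(\lam^2)$. By Lemma~\ref{lem:vir} and \eqref{cE},
\[
\cV_t=\lam^{-2}(kb^2+2H)+o(1)=2\cE+o(1).
\]
Since $\cV\to0$, we have $T_+<\infty$ and $\cV=-(2\cE+o(1))(T_+-t)$. Now $|\cV+kb|\le C\delta\lam$ with $C$ independent of $\delta$, and $\lam\lesssim T_+-t$ by \eqref{size}. Letting $\delta\to0$ gives $b/(T_+-t)\to\sigma^2$. Finally, $(\lam^2)_t=-2b+O(\lam^2)$ gives $\lam/(T_+-t)\to\sigma$.
\end{proof}

Next we take $A=\lam^{-1/2}$ and set
\[
Y=\frac{\cV+kb_*(\lam)}\lam,\qquad\Theta=(1-\lam^{1/4})Y-\lam^{K-5}.
\]

\begin{lemma}\label{lem:bar}
There are $\lam_0,c_0>0$ with the following property. Let a solution with charge $Q_0$, energy $E$ and momentum $P$ have the form \eqref{dec} with $\lam\le\lam_0$.
\begin{enumerate}[\rm(a)]
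\item If $\Theta\ge0$ and $Y\le c_0$, then $\Theta_s>0$.
\item If $\Theta<0$, then $\|\eps\|^2+|\eta|+|\beta-\beta_*|\lesssim\lam^{K-3}$ and $|b-b_*|\lesssim\lam^{K-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $H\sim\|\eps\|^2$. By \eqref{cP}, \eqref{cE} and the definition of $p_*$, we have $|b^2-b_*^2|+|\beta-\beta_*|\lesssim H+\lam^{K+1}$. Inserting this into \eqref{cE} and \eqref{B} gives
\begin{align}
k(b_*^2-b^2)&=2H+O(\lam H+\lam^{K+1}),\label{bb}\\
kB(b,\beta,0)&=kB(p_*)-2H+O(\lam H+\lam^{K+1}).\notag
\end{align}
Since $|b|\lesssim b_*\lesssim\lam$, it follows that $|V_A|\lesssim\lam^{-1/2}H\lesssim\lam^{1/2}|b_*-b|+\lam^K$. Therefore
\begin{equation}\label{YH}
\begin{aligned}
k(b_*-b)&=\lam Y(1+O(\lam^{1/2}))+O(\lam^K),\\
2H&=(b_*+b)\lam Y+O(\lam^{3/2}b_*|Y|+\lam^K).
\end{aligned}
\end{equation}
If $\Theta<0$, then $b_*-b\le C\lam^{K-4}$. Also \eqref{bb} and $H\ge0$ give $b-b_*\le C\lam^{K-1}$. Part (b) now follows from \eqref{bb} and \eqref{cQ}.

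For (a), use Lemmas \ref{lem:mod} and \ref{lem:vir}, the identity \eqref{pstar}, and $H_A\ge0$. They give
\[
(\lam Y)_s\ge k\lam b_*'(b_*-b)-2H-C(\lam^{1/2}H+\lam^{K-1}).
\]
By \eqref{YH}, the first two terms equal $(jb_*-b_*-b)\lam Y$ up to $O(\lam^{3/2}b_*|Y|+\lam^K)$. Since $\lam_s/\lam=-b+O(H+\lam^{K-1})$, we obtain
\[
Y_s\ge(j-1)b_*Y-C(\lam^{1/2}b_*|Y|+\lam^{K-2}).
\]
Assume $\Theta\ge0$. Then $Y\ge\lam^{K-5}$ and $-\lam_s/\lam\ge b_*/2-C\lam Y$, while
\[
\Theta_s=(1-\lam^{1/4})Y_s+\bigl(\tfrac14\lam^{1/4}Y+(K-5)\lam^{K-5}\bigr)\Bigl(-\frac{\lam_s}\lam\Bigr).
\]
If $j=1$ and $c_0$ is small, then $-\lam_s/\lam\ge b_*/4$. Hence
\[
\Theta_s\ge\bigl(\tfrac1{16}\lam^{1/4}-C\lam^{1/2}\bigr)b_*Y+b_*\lam^{K-5}-C\lam^{K-2}>0 .
\]
If $j=2$, then $\lam Y\lesssim b_*$, and the second term in $\Theta_s$ is at least $-C\lam^{1/4}b_*Y$. Hence $\Theta_s\ge\frac12b_*Y-C\lam^{K-2}>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
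Let $U$ be concentrating. Then $Y\to0$, by Lemma~\ref{lem:enss} if $j=1$ and by \eqref{size} if $j=2$. So $\Theta\to0$. If $\Theta\ge0$ at some time near $T_+$, Lemma~\ref{lem:bar}\,(a) would make it strictly increasing afterwards, which is impossible. Hence $\Theta<0$ near $T_+$.

By Lemmas \ref{lem:bar}\,(b) and \ref{lem:mod}, $\lam$ is then decreasing, and
\begin{equation}\label{ode}
\begin{gathered}
\frac{dt}{d\lam}=-\frac\lam{b_*}+O(\lam^{K-7}),\qquad\frac{d\gamma}{d\lam}=-\frac1{\lam b_*}+O(\lam^{K-9}),\\
\frac{dz}{d\lam}=-\frac{\beta_*}{b_*}+O(\lam^{K-7}).
\end{gathered}
\end{equation}
Integrate these equations. After adding constants, $t$, $\gamma$ and $z$ agree with those of $\varpi_*$ at the same value of $\lam$, up to $O(\lam^{K-6})$, $O(\lam^{K-8})$ and $O(\lam^{K-6})$ respectively. Since $\|\pt_t\cW_*\|\lesssim\lam_*^{-3}$, we get $\|\cW-\cW_*\|\lesssim\lam^{K-9}$. Also $\|\zeta\|\lesssim\lam^{(K-5)/2}$. As $K\ge15$, this proves \eqref{close}.

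For existence, let $t_n\uparrow T_*$ and $\lam_n=\lam_*(t_n)$. The inverse function theorem in $(b^2,\beta,\eta)$ gives $p_n$ with $b>0$ such that
\[
Q(W(p_n))=Q_0,\qquad h(p_n)=\lam_n^2\cE,\qquad\pi(p_n)=\lam_nP .
\]
Indeed, the solution has $b^2=b_*^2+O(\lam_n^{K+1})>0$. Let $U_n$ be the solution of \eqref{NLS} with $U_n(t_n)=\cT W(p_n)$, where $(\lam,\gamma,z)$ are those of $\varpi_*(t_n)$. At $t_n$ we have $\eps=0$ and $Y=O(\lam_n^{K-2})$, so $\Theta<0$.

Backward in time, the decomposition persists as long as $\lam\le\lam_0$, by \eqref{size}. The function $\Theta$ stays negative, because it would be increasing at its last zero before $t_n$. Integrating \eqref{ode} from $\lam_n$, we find that $U_n$ satisfies \eqref{close} on $[t_0,t_n]$, with $t_0$ and the constant independent of $n$.

On compact subintervals of $[t_0,T_*)$, $U_n$ is bounded in $H^1$ and $\pt_tU_n$ is bounded in $H^{-1}$. So a subsequence converges, weakly in $H^1$ at each time and locally strongly in $L^2$, to a weak solution $U\in L^\infty_{\rm loc}H^1$ satisfying \eqref{close}. The Strichartz estimate in $L^3_{t,x}$ gives uniqueness in this class, so $U$ is an $H^1$-solution. Letting $t\uparrow T_*$ in \eqref{close} shows that its conserved quantities are $Q_0$, $E$ and $P$.
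\end{proof}

\section{Uniqueness}\label{sec:5}

It remains to show that at most one solution satisfies \eqref{close} when $K$ is large. The key is a polynomial bound for the linearized flow. In this section $\lam$, $b$ and $\beta$ refer to $\varpi_*$.

\begin{lemma}\label{lem:lin}
There is $C_0$, independent of $K$, such that solutions of $\pt_t\zeta=-iE''(\cW_*)\zeta$ satisfy
\[
\|\zeta(t)\|\lesssim\lam(t')^{-C_0}\|\zeta(t')\|\qquad\text{for }t\le t'<T_*\text{ and $t$ near }T_* .
\]
\end{lemma}

\begin{proof}
Write $\zeta=\cT\eps$ and $\mathsf L=E''(W)+G+i\beta\cdot\nabla$. Then $\eps_s=-i\mathsf L\eps-b\Lambda\eps$. The quantity $\mathsf H=\frac12(\mathsf L\eps,\eps)$ equals $H(\eps)+O(\lam\|\eps\|^2)$. Integration by parts gives $|(\mathsf L\eps,\Lambda\eps)|\lesssim\|\eps\|^2$, and $W_s,\beta_s=O(\lam b)$. Hence $|\mathsf H_s|\lesssim b\|\eps\|^2$.

By \eqref{pair} and \eqref{pstar}, up to errors $O(\lam^{K-2}\|\eps\|)$, the pairings satisfy $\pt_sc_\gamma=0$, $\pt_sc_z=0$, and
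\begin{align*}
\pt_sc_\ell&=-2bc_\ell+2c_\gamma+\lam\beta\cdot c_z-2Bc_b-2\Gamma\cdot c_\beta,\\
\pt_sc_b&=c_\ell+\pt_bB\,c_b+\pt_b\Gamma\cdot c_\beta,\\
\pt_sc_\beta&=-\lam c_z+\pt_\beta B\,c_b+\pt_\beta\Gamma\cdot c_\beta,\\
\pt_sc_\eta&=\pt_\eta B\,c_b+\pt_\eta\Gamma\cdot c_\beta .
\end{align*}
Along $\varpi_*$ we have $\lam^2\lesssim b\lesssim\lam$ and $|\beta|\lesssim\lam$. So \eqref{B} gives
\begin{gather*}
|B|+\lam|\pt_\beta B|+b|\pt_bB|+b^2|\pt_\eta B|\lesssim b^2,\\
|\Gamma|+\lam|\pt_\beta\Gamma|+b|\pt_b\Gamma|+|\pt_\eta\Gamma|\lesssim b\lam .
\end{gather*}
Therefore the vector
\[
\tilde c=(c_\ell,\ c_\gamma/b,\ \lam^2c_z/b,\ bc_b,\ \lam c_\beta,\ b^2c_\eta)
\]
satisfies $|\tilde c_s|\lesssim b|\tilde c|+\lam^{K-4}\|\eps\|$.

We also have $\sum_\xi(\eps,i\xi)^2\lesssim\lam^{-8}|\tilde c|^2$ and $|\tilde c|\lesssim\lam^{-2}\|\eps\|$. Put $\mathsf N=\mathsf H+\lam^{-9}|\tilde c|^2$. By \eqref{coer},
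\[
\|\eps\|^2+\lam^{-9}|\tilde c|^2\lesssim\mathsf N\lesssim\lam^{-13}\|\eps\|^2,\qquad|\mathsf N_s|\le C_1b\,\mathsf N .
\]
The integer $K$ affects only higher order terms in these estimates. So $C_1$ is independent of $K$, once $\lam$ is small depending on $K$. Since $b=-\lam_s/\lam$, integration gives $\mathsf N(t)\le(\lam(t)/\lam(t'))^{C_1}\mathsf N(t')$. Returning to $\zeta$ proves the lemma.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm}]
Choose $K\ge3C_0+15$. By Proposition~\ref{prop:main}, it suffices to show that two solutions $U,U'$ satisfying \eqref{close} coincide. Their difference $d=U'-U$ solves
\[
\pt_td=-iE''(\cW_*)d+f,\qquad f=iN''\bigl(\tfrac12(U+U')-\cW_*\bigr)d .
\]
The product of two $H^1(\R^4)$ functions lies in $W^{1,4/3}$, so $\|f\|_{W^{1,4/3}}\lesssim\lam^{K/3}\|d\|$.

Starting near $T_*$, define $t_{n+1}=t_n+\lam_n^4$, where $\lam_n=\lam(t_n)$. Then $t_n\uparrow T_*$, and $\sum_{l\ge n}\lam_l^5\lesssim\int_{t_n}^{T_*}\lam\,dt\lesssim\lam_n$. The operator $N''(\cW_*)$ has norm $O(\lam^{-3})$ on $H^1$. So on $[t_n,t_{n+1}]$ it is a small perturbation in the endpoint Strichartz estimate. On this interval, $d$ therefore differs from the linearized evolution of $d(t_{n+1})$ by at most $C\lam_n^{K/3}M_n$ in $H^1$, where $M_n=\sup_{t\ge t_n}\|d(t)\|<\infty$.

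Propagate these differences backward by Lemma~\ref{lem:lin}. Since $\lam^{-C_0}\|d\|\to0$ as $t\uparrow T_*$, we obtain
\[
M_n\lesssim\sum_{l\ge n}\lam_l^{K/3-C_0}M_l\lesssim\lam_nM_n .
\]
Hence $M_n=0$ for large $n$, and $U=U'$.
\end{proof}

\appendix

\section{Uniqueness and nondegeneracy of the ground state}\label{sec:A}

Uniqueness and nondegeneracy for quadratic systems are the subject of the recent preprint \cite{CW}, and we claim no novelty for Proposition~\ref{prop:gs}. We give a proof in order to be self-contained. It follows the familiar strategy of combining a count of sign changes with orthogonality relations, as in \cite{FL}.

Ground states minimize the action on the Nehari manifold \cite{FHI}. Replacing a minimizer by its modulus shows that it is a gauge transform of a positive pair $(\phi,\psi)$. Then $\psi=R\phi^2$ with $R=(-\kappa\Delta+2)^{-1}$, and $\phi$ maximizes $(\phi^2,R\phi^2)/\|\phi\|^4$. By the strict Riesz rearrangement inequality \cite{L77}, $\phi$ and $\psi$ are radially nonincreasing about some point. They are smooth and decay exponentially. All ground states have $E=0$, and they have the same values of $Q$ and $N$.

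By \eqref{GN}, each ground state minimizes $E$ on $\{Q=Q_0\}$. So $L\ge0$ on $\{G\Phi\}^\perp$. Since $(L_+\Phi,\Phi)=-3N(\Phi)$, the operator $L_+$ has exactly one negative eigenvalue. Formula \eqref{Lminus} gives $\ker L_-$.

The off-diagonal entries of $L_+$ are negative. On spherical harmonics of degree one, $-(\phi',\psi')$ is a nonnegative null vector. By the Perron--Frobenius argument, zero is the lowest eigenvalue there and is simple. It follows that $L_+>0$ in all higher degrees. It remains to prove uniqueness and the absence of a radial kernel.

\begin{lemma}\label{lem:gauss}
Let $\psi$ be an average of second components of positive radial ground states. Then $\psi$ is strictly decreasing. If $\omega$ is radially nonincreasing and $\omega\psi$ is Schwartz, then
\[
\|\psi\|_{L^2}^2\int\omega\,\psi(-\Delta\psi)\ge\|\nabla\psi\|_{L^2}^2\int\omega\,\psi^2 .
\]
\end{lemma}

\begin{proof}
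For a ground state put $\Phi_n=(-r^{-1}\pt_r)^n\Phi$, so that $\Phi_0,\Phi_1\ge0$. The derivation $r^{-1}\pt_r$ intertwines the radial Laplacians in dimensions $d$ and $d+2$. Let $L_+^{(n)}$ be $L_+$ acting on radial functions in dimension $4+2n$, which is equivalent to $L_+$ in degree $n$. By the Leibniz rule, $L_+^{(n)}\Phi_n$ is a positive combination of products of components of $\Phi_1,\dots,\Phi_{n-1}$. For $n\ge2$ we have $L_+^{(n)}>0$. Testing with the negative part of $\Phi_n$ then gives $\Phi_n\ge0$, by induction. By Bernstein's theorem,
\[
\psi(x)=\int_{(0,\infty)}e^{-\tau|x|^2}d\mu(\tau)
\]
for a finite positive measure $\mu$. This representation is preserved by averaging.

By truncation we may assume that $\omega$ is bounded. Choose $(\tau,\tau')$ at random with law proportional to $(\tau+\tau')^{-2}d\mu\,d\mu$. Then choose $x$ with density proportional to $e^{-(\tau+\tau')|x|^2}$. Altogether $x$ has density $\psi^2/\|\psi\|_{L^2}^2$, and
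\[
\|\psi\|_{L^2}^{-2}\int\omega\,\psi(-\Delta\psi)=\mathbb E\bigl[\omega(x)(8\tau-4\tau^2|x|^2)\bigr]\ge\mathbb E\Bigl[\mathbb E(\omega\mid\tau,\tau')\frac{8\tau\tau'}{\tau+\tau'}\Bigr].
\]
Here we used Chebyshev's inequality for two nonincreasing functions of $|x|$. Both factors on the right are nondecreasing in $\tau$ and in $\tau'$. The weight $(\tau+\tau')^{-2}$ is log-supermodular, so they are positively correlated by the FKG inequality \cite{FKG}. Their means are $\|\psi\|_{L^2}^{-2}\int\omega\psi^2$ and $\|\psi\|_{L^2}^{-2}\|\nabla\psi\|_{L^2}^2$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:gs}]
Let $(\phi_1,\psi_1)$ and $(\phi_2,\psi_2)$ be positive radial ground states. Suppose that $(f,g)\ne0$ is either their difference $(\phi_2-\phi_1,\psi_2-\psi_1)$, or, if they coincide, a radial element of $\ker L_+$. Write $\tilde\phi=\frac12(\phi_1+\phi_2)$ and $\tilde\psi=\frac12(\psi_1+\psi_2)$. In both cases
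\begin{equation}\label{fg}
(-\Delta+1-2\psi_1)f=2\phi_2g,\qquad(-\kappa\Delta+2)g=2\tilde\phi f,
\end{equation}
and
\begin{equation}\label{orth}
\int\phi_1\phi_2g=0,\qquad\int\tilde\phi\tilde\psi f=0,\qquad\int(\tilde\phi f+2\tilde\psi g)=0 .
\end{equation}
The first relation follows by testing \eqref{fg} with $\phi_1$. For a difference, the other two express the equality of $N$ and of $Q$. For a kernel element, they follow by testing with $(0,\psi)$ and $\Lambda\Phi$. Neither $f$ nor $g$ vanishes identically, so $g$ changes sign. Exchanging the indices allows us to reverse the sign of $(f,g)$.

We claim that $g$ changes sign only once. Otherwise we may assume that it has a positive local maximum at some $r_*$ and takes negative values on both sides of $r_*$. Then $f(r_*)>0$ by \eqref{fg}. Let $F_l=(f_l,g_l)$, $l=1,2$, be the restrictions of $(\min(f,0),\min(g,0))$ to $r<r_*$ and to $r>r_*$. With $L_+$ taken at $(\phi_1,\psi_1)$, \eqref{fg} gives
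\[
(L_+F_l,F_l)=\int2\phi_2gf_l+2\tilde\phi fg_l-4\phi_1f_lg_l\le3\int(\phi_2-\phi_1)f_lg_l\le0 .
\]
Some nonzero combination of $F_1$ and $F_2$ is orthogonal to the negative eigenfunction of $L_+$, and so lies in $\ker L_+$. It vanishes near $r_*$, which contradicts uniqueness for ordinary differential equations. This proves the claim.

Normalize $g$ to be first nonnegative and then nonpositive. By \eqref{fg} and \eqref{orth},
\[
-r^3\phi_1^2(f/\phi_1)'=2\int_0^r\phi_1\phi_2\,g\,s^3ds\ge0 .
\]
Thus $f/\phi_1$ is nonincreasing, and $f$ changes sign once, from positive to negative. Since $\tilde\psi$ is strictly decreasing, the second relation in \eqref{orth} yields $\int\tilde\phi f<0$.

Put $\varrho=\frac12(\phi_1^2+\phi_2^2)=(-\kappa\Delta+2)\tilde\psi$, $\omega=g/\tilde\psi$, and $\omega_0=2\tilde\phi f/\varrho$. The function $\omega_0$ is an increasing function of $f/\phi_1$, so it is nonincreasing in $r$. The flux $n=\kappa r^3\tilde\psi^2\omega'$ vanishes at $0$ and at $\infty$, and
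\[
n'=r^3\varrho\,\tilde\psi\,(\omega-\omega_0).
\]
On a maximal interval where $n>0$, the difference $\omega-\omega_0$ would be increasing. Then $n'$ could not pass from positive to negative values, which is impossible. So $\omega$ is nonincreasing. By \eqref{fg}, \eqref{orth} and Lemma~\ref{lem:gauss},
\[
0=\int\omega\,\tilde\psi(-\kappa\Delta+2)\tilde\psi\ge\Bigl(2+\kappa\frac{\|\nabla\tilde\psi\|_{L^2}^2}{\|\tilde\psi\|_{L^2}^2}\Bigr)\int\tilde\psi g .
\]
Together with $\int\tilde\phi f<0$, this contradicts the last relation in \eqref{orth}.
\end{proof}

\end{document}
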